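\documentclass[11pt]{amsart}
\usepackage{amssymb,esint}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\be{\begin{equation}}
\def\ee{\end{equation}}
\def\e{\epsilon}
\def\p{\partial}
\def\R{{\bf R}}
\def\ddb{\sqrt{-1}\,\partial\bar\partial}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\osc}{osc}
\def\HJ{\operatorname{Hess}^J}

\begin{document}

\title[Scalar curvature and compactness of Fano manifolds]{Scalar curvature, Ricci curvature and compactness of Fano manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On a Fano manifold with a K\"ahler metric in the canonical class and bounded Sobolev constant, we show that an $L^p$ bound for the scalar curvature implies an $L^p$ bound for the Ricci curvature, for every finite $p$ larger than the complex dimension. As a result, Anderson's compactness theorem holds for Fano manifolds with the scalar curvature in place of the Ricci curvature. This removes the other assumptions from a theorem of Tian and Qi S. Zhang and gives the optimal range of H\"older exponents. It also follows that along the K\"ahler Ricci flow on a Fano manifold the Ricci curvature is uniformly bounded in every $L^p$, $p<\infty$. The main tool is a Calder\'on-Zygmund inequality for the complex Hessian which needs no bound on the injectivity radius or the full curvature.
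\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

By a theorem of Anderson \cite{An}, closed $n$-manifolds with bounded Ricci curvature, bounded volume and injectivity radius bounded below form a precompact class in the $C^{1,\alpha}$ topology. There is a version for Ricci curvature bounded in $L^p$, $p>n/2$; see also \cite{Pe}. Along the K\"ahler Ricci flow on a Fano manifold, however, it is the scalar curvature that is known to be bounded. With this in mind, Tian and Qi S. Zhang \cite{TZq} proved $C^{1,\alpha}$ compactness of Fano manifolds, for some small $\alpha$, under a lower bound for the injectivity radius or for the local entropy. They also assume a Sobolev inequality, two-sided volume bounds for balls, a diameter bound, a $C^1$ bound for the Ricci potential and an $L^\infty$ bound for the scalar curvature.

We show that, of these five assumptions, only the last one is needed, and only in integral form. The reason is that the scalar curvature controls the whole Ricci tensor, even when the manifolds degenerate.

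Let us fix the notation. Unless stated otherwise, $(M,g,J)$ is a closed connected K\"ahler manifold of real dimension $n\ge4$, with K\"ahler form $\omega$ and Ricci form $\rho$. The scalar curvature $R$ and the Laplacian $\Delta$ are the Riemannian ones. We write $dg$ for the volume element, $|A|$ for the volume of a set, $\omega_n$ for the volume of the unit ball of $\R^n$, and $2^*=2n/(n-2)$. The complex Hessian $\HJ v$ is the $J$-invariant part of $\nabla^2v$; it is the symmetric tensor corresponding to $\ddb v$. Besides the $L^p$ norm $\|\cdot\|_p$ we use
\[
\|f\|_{p,*}=\sup_{x\in M}\|f\|_{L^p(B(x,1))}.
\]
Fix $p\in(n/2,\infty)$ and $\Lambda>0$.

\medskip
\noindent{\bf Basic assumptions}:

{\it Assumption 1. $2\pi c_1(M)=\lambda[\omega]$ with $|\lambda|\le1$, and $|M|\le\Lambda$.}

{\it Assumption 2. $\|R\|_p\le\Lambda$.}
\medskip

For a Fano manifold with $\omega\in2\pi c_1(M)$, Assumption 1 is automatic, since the volume is bounded in terms of $n$ \cite{KMM}. Assumption 1 provides a Ricci potential $u$, unique up to a constant:
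\be\label{pot}
\Ric+\HJ u=\lambda g,\qquad \Delta u=n\lambda-R.
\ee
Some of the statements involve the Sobolev inequality
\be\label{sob}
\|w\|_{2^*}^2\le s_0\int_M(|\nabla w|^2+w^2)\,dg,\qquad w\in C^\infty(M),
\ee
or the local form of Perelman's entropy \cite{P}.

\begin{definition}
For a domain $D\subset M$ and $\tau>0$,
\[
\mu(g,\tau,D)=\inf\int_D\big[\tau(4|\nabla w|^2+Rw^2)-w^2\log w^2\big]dg-\frac n2\log(4\pi\tau)-n,
\]
where the infimum is over $w\in C_c^\infty(D)$ with $\|w\|_2=1$.
\end{definition}

Our first result is the following.

\begin{theorem}[compactness]\label{thcomp}
There is $\eta=\eta(n)>0$ with the following property. Given $r_0>0$, consider the K\"ahler manifolds which satisfy the basic assumptions and one of the conditions

(a) the injectivity radius is at least $r_0$;

(b) $\mu(g,\tau,B(x,r_0))\ge-\eta$ for all $x\in M$ and $0<\tau\le r_0^2$.

\noindent This class is precompact in the weak $W^{2,p}$ topology and in the $C^\beta$ topology for every $\beta<2-n/p$.

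In particular, Fano manifolds with $\omega\in2\pi c_1(M)$, $|R|\le\Lambda$ and (a) or (b) are precompact in $C^{1,\alpha}$ for every $\alpha<1$.
\end{theorem}

Here $C^\beta$ means $C^{1,\beta-1}$ if $\beta>1$. Convergence refers to both $g$ and $J$, after pulling back by diffeomorphisms.

\begin{remark}
(a). The theorem contains \cite[Theorem 1.2]{TZq}. The entropy condition is printed there with a supremum over $\tau$ and $x$. We read it as a condition on all $\tau$ and $x$, which is how it is used in the proof.

(b). The exponents cannot be improved. At the end of Section 6 we show that a bound on $|R|$ does not give a $C^{1,1}$ bound, and that under condition (b) even $C^0$ compactness fails for $p=n/2$.

(c). We do not know whether part (a) remains true for arbitrary K\"ahler classes.
\end{remark}

Theorem \ref{thcomp} rests on the next estimate, which is the main result of the paper. It assumes neither (a) nor (b).

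\begin{theorem}[scalar curvature controls Ricci curvature]\label{thric}
If $(M,g,J)$ satisfies the basic assumptions and (\ref{sob}), then
\[
\|\Ric\|_p\le C(n,p,\Lambda,s_0).
\]
\end{theorem}

The corresponding statement for $p=\infty$ is false. The theorem makes the regularity theory of Tian and Zhenlei Zhang \cite{TZz} available, so it also describes what happens when (a) and (b) fail.

\begin{corollary}[structure of limits]\label{colim}
A sequence satisfying the basic assumptions and (\ref{sob}) with uniform constants has a Gromov-Hausdorff convergent subsequence. Outside a closed set of Hausdorff codimension at least $4$ the limit is a manifold, and there the metrics converge in $C^\beta_{loc}$ for every $\beta<2-n/p$.
\end{corollary}

Next we turn to the normalized K\"ahler Ricci flow on a Fano manifold,
\be\label{krf}
\p_t\omega=\omega-\rho,\qquad \omega(0)\in2\pi c_1(M),
\ee
which exists for all time by Cao \cite{Ca}.

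\begin{theorem}[$L^p$ bounds along the flow]\label{thflow}
For every solution of (\ref{krf}) and every $p<\infty$,
\[
\sup_{t\ge0}\int_M|\Ric(g(t))|^p\,dg(t)\le C(p,g(0)).
\]
\end{theorem}

\begin{remark}
(a). Tian and Zhenlei Zhang \cite{TZz} proved this for $p=4$. To our knowledge no larger exponent was known in general. They also showed that the bound for one $p>n/2$ implies the Hamilton-Tian conjecture, which settled it in complex dimension at most $3$. Theorem \ref{thflow} verifies their hypothesis in all dimensions. The conjecture itself was proved by Chen and Wang \cite{CW} and by Bamler \cite{Ba}, whose results are not used here.

(b). We do not decide whether the Ricci curvature is uniformly bounded in $L^\infty$ along (\ref{krf}).
\end{remark}

The linear estimate behind these results is Riemannian.

\begin{theorem}[Calder\'on-Zygmund inequality]\label{thcz}
Let $(M,g)$ be a closed Riemannian manifold of dimension $n\ge3$ satisfying (\ref{sob}) and $\|\Ric\|_{p,*}\le\Lambda$, where $p>n/2$. Let $2<q<\infty$. If a smooth $1$-form $\alpha$ and a smooth $2$-form $F$ satisfy $d^*(d\alpha-F)=0$, then
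\be\label{cz}
\|d\alpha\|_{q,*}\le C\big(\|F\|_{q,*}+\|\alpha\|_{2,*}\big),\qquad C=C(n,p,q,\Lambda,s_0).
\ee
If $g$ is K\"ahler, then for every smooth function $v$
\be\label{czk}
\|\HJ v\|_{q,*}\le C\big(\|\Delta v\|_{q,*}+\|\nabla v\|_{2,*}\big).
\ee
\end{theorem}

For the full Hessian, the estimate of \cite{GP} assumes a lower bound on the injectivity radius in addition to a Ricci bound. The complex Hessian is better behaved because of a spectral gap for coclosed $1$-forms on cones. This gap goes back to Cheeger and Tian \cite{ChT}. It is the reason why harmonic functions of subquadratic growth on Calabi-Yau cones are pluriharmonic; see \cite{CH,HS,Chi}.

We use the gap through the distance from $\alpha$ to the exact forms, measured against a heat kernel. Along the K\"ahler Ricci flow this energy, and its iteration over the scales at which the entropy is almost constant, are due to Jian and Song \cite{JS}; see also Li and J. Zhang \cite{LZ}. Those papers use it to bound the scalar curvature. Here we need the almost sharp rate of decay, on a fixed manifold and with a source term. This comes from Lemma \ref{legap}.

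The following standard facts will be used several times.

\medskip
\noindent{\it Property S.}

1. If (\ref{sob}) holds for functions with compact support in $B(x,\ell)$, $\ell\le1$, then $|B(x,\ell)|\ge\kappa\ell^n$ with $\kappa=\kappa(n,s_0)>0$ \cite{He}.

2. Let $W\ge0$ and $Q(w)=\int(|\nabla w|^2+Ww^2)$. Suppose that $\int w^2\log w^2\le A\tau Q(w)-\frac n2\log\tau+A$ for $0<\tau\le\tau_0$ and all $w\in C_c^\infty(D)$ with $\|w\|_2=1$. Then $\|w\|_{2^*}^2\le C(n,A,\tau_0)(Q(w)+\|w\|_2^2)$ on $C_c^\infty(D)$ \cite[Chapter 2]{Da}.

3. If $\|R\|_p\le\Lambda$, then $\int|R|w^2\le\e\|w\|_{2^*}^2+C(n,p,\Lambda,\e)\|w\|_2^2$ for all $\e>0$, by H\"older's and Young's inequalities.

4. If a bounded function $G\ge0$ satisfies $G(t)\le\frac12G(s)+A(t-s)^{-k}+A'$ for $a\le s<t\le b$, then $G(b)\le C(k)(A(b-a)^{-k}+A')$.
\medskip

The paper is arranged as follows. In Section 2 we bound the Ricci potential. In Section 3 we prove the decay estimate for exact $2$-forms. Section 4 treats the harmonic radius and the set where it is small. Theorem \ref{thcz} is proved in Section 5, and the remaining results in Section 6. Sections 3 to 5 do not depend on Section 2.

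\section{A bound for the Ricci potential}

In this section we show that no assumption on the Ricci potential is needed. The Sobolev inequality alone does not exclude a thin neck across which $u$ changes by a large amount, so we use the K\"ahler Ricci flow for a short time. Jiang \cite{Ji} used the flow to bound the Ricci potential at positive times, starting from a lower Ricci bound and a diameter bound.

\begin{lemma}\label{lepot}
Under the basic assumptions and (\ref{sob}), $\osc_Mu\le C(n,p,\Lambda,s_0)$.
\end{lemma}

\begin{proof}
{\it Step 1. Estimates along the flow.}
Let $g_t$ solve $\p_tg=-2\Ric$ with $g_0=g$. Its K\"ahler class is $c(t)[\omega]$, where $c(t)=1-2\lambda t$, so the flow exists on $[0,1/4]$ by \cite{Ca}. Put
\[
U=u+\int_0^t(n\lambda-cR)\,ds.
\]
Since $\p_t\omega=-2\rho$ and $\p_t\rho=\ddb R$, we have $\ddb U=\lambda\omega_t-c\rho_t$. Taking the trace,
\be\label{Uheat}
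\p_tU=\Delta U=n\lambda-cR.
\ee
Let $R_-=\max(-R,0)$. From $\p_tR\ge\Delta R+\frac2nR^2$ and $\p_tdg_t=-R\,dg_t$ we get
\[
\frac d{dt}\int R_-^p\,dg_t\le\Big(1-\frac{2p}n\Big)\int R_-^{p+1}dg_t\le0.
\]
The volume of $g_t$ is $c^{n/2}|M|$, and the average of $R$ is $n\lambda/c$. Hence
\be\label{L1}
\int_M(|R|+|\Delta U|)\,dg_t\le C_1,\qquad0\le t\le1/4.
\ee

If $\|w\|_2=1$, Jensen's inequality gives $\int w^2\log w^2\le\frac n2\log\|w\|_{2^*}^2$. With (\ref{sob}) and Property S3 this shows $\mu(g_0,\tau,M)\ge-C$ for $0<\tau\le1$. Perelman's inequality $\mu(g_t,\tau,M)\ge\mu(g_0,\tau+t,M)$ \cite{P} now yields, for $t\le1/4$, $\tau\le1/2$ and $\int w^2dg_t=1$,
\be\label{lsiflow}
\int w^2\log w^2\,dg_t\le\tau\int(4|\nabla w|^2+Rw^2)\,dg_t-\frac n2\log\tau+C.
\ee
Fix $t_0\in(0,1/4]$ so small that
\be\label{t0}
s_0(2C_1t_0)^{2/n}\le1/2.
\ee
From now on the constants may depend on $t_0$.

\medskip
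{\it Step 2. We prove that $|\nabla U|\le C$ at time $t_0$.}
On $[t_0/2,t_0]$ the maximum principle gives $R\ge-n/t_0$. Take $s<t$ in this interval, put $T=t-s$, and let $\phi>0$ solve the heat equation along the flow. Following Davies \cite{Da}, at time $s+\vartheta$ set $q=T/(T-\vartheta)$ and $w=\phi^{q/2}/\|\phi^{q/2}\|_2$. Then
\[
\frac d{d\vartheta}\log\|\phi\|_q=\frac1T\int w^2\log w^2-\frac{q-1}{q^2}\int(4|\nabla w|^2+Rw^2)-\frac1{q^2}\int Rw^2.
\]
Apply (\ref{lsiflow}) with $\tau=\vartheta(T-\vartheta)/T$ and integrate over $0<\vartheta<T$. We obtain
\be\label{ultra}
\|\phi(t)\|_\infty\le C(t-s)^{-n/2}\|\phi(s)\|_1.
\ee

Fix $x\in M$. Let $\nu_s$ be the probability measure with $\phi(x,t)=\int\phi(s)\,d\nu_s$ for all solutions $\phi$ of the heat equation. By (\ref{ultra}) its density is at most $C(t-s)^{-n/2}$. Since $(\p_t-\Delta)|\nabla U|^2=-2|\nabla^2U|^2$, the function $G(s)=\sup_M|\nabla U(s)|^2$ is nonincreasing, and
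\[
|\nabla U|^2(x,t)\le\int|\nabla U(s)|^2d\nu_s.
\]
We may assume $G(s)>0$. Put $a=U(x,t)$ and $b=G(s)^{1/2}$. From $(\p_t-\Delta)(U-a)^2=-2|\nabla U|^2$ we get
\[
\int(U(s)-a)^2d\nu_s\le2(t-s)G(s)\le b^2/4.
\]
So the set $\{|U(s)-a|\ge b\}$ has $\nu_s$ measure at most $1/4$. On the other hand, multiply $\Delta U$ by the truncation of $U-a$ at the levels $\pm b$ and integrate. By (\ref{L1}),
\[
\int_{\{|U(s)-a|<b\}}|\nabla U(s)|^2dg_s\le C_1b.
\]
Adding the contributions of the two sets,
\[
G(t)\le\tfrac14G(s)+C(t-s)^{-n/2}G(s)^{1/2}\le\tfrac12G(s)+C(t-s)^{-n}.
\]
Property S4 gives $G(t_0)\le C$.

\medskip
{\it Step 3. We prove that $\osc U(t_0)\le C$.}
At time $t_0$, by (\ref{Uheat}) and Step 2,
\[
\int Rw^2=\frac1c\int\big(n\lambda w^2+2w\langle\nabla w,\nabla U\rangle\big)\le C\int(|\nabla w|^2+w^2).
\]
Thus (\ref{lsiflow}) and Property S2 give a uniform Sobolev inequality for $g_{t_0}$. By Property S1 its unit balls have volume bounded below. As the total volume is bounded, so is the diameter. The claim follows from Step 2.

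\medskip
{\it Step 4. We return to time $0$.}
Let $j_t=dg_t/dg_0$, so that $\p_tj_t=-Rj_t$. By (\ref{L1}),
\[
\int_M\int_0^{t_0}|\p_tj_t|\,dt\,dg_0\le C_1t_0.
\]
Hence $\int_0^{t_0}|\p_tj_t|\,dt\le1/2$ outside a set $E$ with $|E|_{g_0}\le2C_1t_0$. Outside $E$ we therefore have $j_t\ge1/2$, then $\int_0^{t_0}|R|\,dt\le1$, and so $|U(t_0)-u|\le C$. By Step 3 we can add a constant to $u$ so that $|u|\le C_2$ outside $E$.

For $k\ge C_2$, the function $w=(u-k)^+$ vanishes outside $E$. By H\"older's inequality and (\ref{t0}), the term $s_0\|w\|_2^2$ in (\ref{sob}) can be absorbed. With $A_k=\{u>k\}$ we get
\[
\|w\|_{2^*}^2\le2s_0\int|\nabla w|^2\le2s_0\|\Delta u\|_p\|w\|_{2^*}|A_k|^{1-\frac1p-\frac1{2^*}}.
\]
So $|A_{k'}|\le C(k'-k)^{-2^*}|A_k|^{2^*(1-1/p)-1}$ for $k'>k$. The last exponent exceeds $1$ because $p>n/2$. De Giorgi's iteration gives $u\le C$. The same argument applies to $-u$.
\end{proof}

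\section{A decay estimate for exact two-forms}

The aim of this section is to show that an exact and coclosed $2$-form can grow, in the mean and towards small scales, only more slowly than any power. For later use we work with a weight.

Let $(M,g)$ be a closed Riemannian manifold with a smooth measure $m=e^{-\psi}dg$, and let $L=\Delta-\langle\nabla\psi,\nabla\cdot\rangle$. We assume that for some $N\in(n,n+1]$ and $\kappa>0$
\be\label{BE}
\Ric+\nabla^2\psi-\frac{d\psi\otimes d\psi}{N-n}\ge-g,
\ee
\be\label{ahl}
\kappa r^n\le m(B(x,r))\le\kappa^{-1}r^n\qquad(x\in M,\ 0<r\le1).
\ee
Constants depend only on $n$, $\kappa$, and on $\e$ when it is present. The adjoint of $d$ with respect to a measure $\nu$ is denoted $d^*_\nu$. Forms are normed so that $|d\gamma|^2\le2|\nabla\gamma|^2$ for $1$-forms $\gamma$.

Fix $x\in M$. Let $H_t=e^{-f}$ be the heat kernel of $L$ based at $x$, and let $\nu_t=H_tm$. For $0<t\le1$ we have the Gaussian bounds \cite{JLZ}, the Li-Yau inequality \cite{Li1} and the logarithmic Sobolev inequality \cite[Section 5.5]{BGL}:
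\be\label{gauss}
C^{-1}t^{-n/2}e^{-Cd(x,\cdot)^2/t}\le H_t\le Ct^{-n/2}e^{-d(x,\cdot)^2/(Ct)},
\ee
\be\label{liyau}
|\nabla f|^2\le2LH_t/H_t+C/t,
\ee
\be\label{lsi}
\int\phi^2\log\phi^2\,d\nu_t\le Ct\int|\nabla\phi|^2d\nu_t\quad\text{if }\int\phi^2d\nu_t=1.
\ee
Multiply (\ref{liyau}) by $\phi^2$ and note that $\int\phi^2LH_t\,dm=2\int\phi\langle\nabla\phi,\nabla f\rangle d\nu_t$. This gives
\be\label{hardy}
\int\phi^2|\nabla f|^2d\nu_t\le C\int\big(|\nabla\phi|^2+\phi^2/t\big)d\nu_t
\ee
for Lipschitz functions $\phi$. Finally, put
\[
T=\nabla^2f-\frac g{2t}.
\]
The first lemma is a form of the entropy formula of Ni \cite{Ni} and X.-D. Li \cite{Li2}.

\begin{lemma}\label{leent}
For $0<a<b\le1$,
\[
\int_a^bt\int|T|^2d\nu_t\,dt\le C+\frac{N-n}4\log\frac ba.
\]
\end{lemma}

\begin{proof}
Let $I(t)=\int|\nabla f|^2d\nu_t=\int Lf\,d\nu_t$. Then $\frac d{dt}\int f\,d\nu_t=I$, and by Bochner's formula
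\[
I'=-2\int\big(|\nabla^2f|^2+(\Ric+\nabla^2\psi)(\nabla f,\nabla f)\big)d\nu_t.
\]
Write $y=\langle\nabla\psi,\nabla f\rangle$. By (\ref{BE}) the integrand is at least
\[
|T|^2+\frac{Lf+y}t-\frac n{4t^2}+\frac{y^2}{N-n}-|\nabla f|^2\ \ge\ |T|^2+\frac{Lf}t-\frac N{4t^2}-|\nabla f|^2.
\]
Therefore $W=tI+\int f\,d\nu_t-\frac n2\log t$ satisfies
\[
W'\le-2t\int|T|^2d\nu_t+\frac{N-n}{2t}+2tI.
\]
By (\ref{hardy}) with $\phi=1$ we have $tI\le C$. Volumes of large balls grow at most exponentially, so (\ref{gauss}) gives $|\int f\,d\nu_t-\frac n2\log t|\le C$. Thus $|W|\le C$, and we integrate from $a$ to $b$.
\end{proof}

The next lemma is the key point. On $\R^n$ the constant $1/(2t)$ is attained by the rotation fields. We only know that $T$ is small in an integral sense, and a slow truncation makes up for this.

\begin{lemma}\label{legap}
For each $\e\in(0,1)$ there is $\delta>0$ with the following property. Suppose
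\be\label{good}
t\le\delta\qquad\text{and}\qquad t^2\int|T|^2d\nu_t\le\delta^2.
\ee
Then every smooth $1$-form $\beta$ with $d^*_{\nu_t}\beta=0$ satisfies
\[
\int|\nabla\beta|^2d\nu_t\ge\frac{1-\e}{2t}\int|\beta|^2d\nu_t.
\]
\end{lemma}

\begin{proof}
Write $\nu=\nu_t$. For every $1$-form $\gamma$, the weighted Bochner identity reads
\[
\int(|d\gamma|^2+|d_\nu^*\gamma|^2)\,d\nu=\int\big(|\nabla\gamma|^2+(\Ric+\nabla^2\psi+\nabla^2f)(\gamma,\gamma)\big)d\nu.
\]
Using $|d\gamma|^2\le2|\nabla\gamma|^2$ and (\ref{BE}), we obtain
\be\label{korn}
\int(|\nabla\gamma|^2+|d_\nu^*\gamma|^2)\,d\nu\ge\int\Big(\frac1{2t}-1-|T|\Big)|\gamma|^2d\nu.
\ee

We may assume that $\int|\beta|^2d\nu=1$ and $t\int|\nabla\beta|^2d\nu\le1/2$. By (\ref{lsi}) and Kato's inequality, $\int|\beta|^2\log|\beta|^2d\nu\le C$. So, given $\zeta>0$, there is $A=A(n,\kappa,\zeta)$ with
\[
\int_{\{|\beta|>A\}}|\beta|^2d\nu\le\zeta.
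\]
Choose a smooth $\chi:[0,\infty)\to[0,1]$ with $\chi=1$ on $[0,A]$, $\chi=0$ on $[A',\infty)$ and $|s\chi'(s)|\le\zeta$. This is possible with $A'=Ae^{2/\zeta}$. The form $\gamma=\chi(|\beta|)\beta$ satisfies
\[
|\gamma|\le A',\qquad|\nabla\gamma|\le(1+\zeta)|\nabla\beta|,\qquad1-\zeta\le\int|\gamma|^2d\nu\le1.
\]
Since $d_\nu^*\beta=0$, we also have $|d_\nu^*\gamma|=|\chi'(|\beta|)\langle d|\beta|,\beta\rangle|\le\zeta|\nabla\beta|$. Now (\ref{korn}) and (\ref{good}) give
\[
\big((1+\zeta)^2+\zeta^2\big)\,2t\int|\nabla\beta|^2d\nu\ge1-\zeta-2\delta-2A'^2\delta.
\]
Choose first $\zeta$ and then $\delta$ small.
\end{proof}

\begin{lemma}\label{ledecay}
For each $\e>0$ there are $\sigma\in(0,1)$ and $C$ with the following property. Suppose that $N-n\le\sigma$. Let $\alpha$ be a smooth $1$-form and $F$ a smooth $2$-form with
\[
d_m^*(d\alpha-F)=0,\qquad|F|\le G+\sigma|d\alpha|
\]
for some continuous function $G\ge0$. Then for $0<\tau\le1/2$
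\[
\fint_{B(x,\sqrt\tau)}|d\alpha|^2dm\le C\tau^{-\e}\int|\alpha|^2d\nu_1+C\int_\tau^1\Big(\frac t\tau\Big)^{\e}\Big(\int G^2d\nu_t\Big)\frac{dt}t.
\]
\end{lemma}

\begin{proof}
It suffices to prove this for small $\e$, with $5\e$ in place of $\e$. Let $\beta=\beta_t=\alpha-d\phi_t$ be the form of least $L^2(\nu_t)$ norm among those that differ from $\alpha$ by an exact form. It is smooth in space and time, and $d^*_{\nu_t}\beta=0$. Put
\[
D(t)=\int|\beta|^2d\nu_t,\qquad E(t)=\int|\nabla\beta|^2d\nu_t,\qquad a(t)=\int G^2d\nu_t.
\]
The form $\p_t\beta$ is exact, hence orthogonal to $\beta$ in $L^2(\nu_t)$. So
\[
D'=\int|\beta|^2LH_t\,dm=\int L|\beta|^2\,d\nu_t.
\]
We insert the Weitzenb\"ock formula
\[
\tfrac12L|\beta|^2=|\nabla\beta|^2+(\Ric+\nabla^2\psi)(\beta,\beta)-\langle dd_m^*\beta+d_m^*d\beta,\beta\rangle.
\]
The exact term $dd_m^*\beta$ again integrates to zero, and $d_m^*d\beta=d_m^*F$. Therefore
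\[
D'\ge2E-2D-2\int\langle F,d\beta-df\wedge\beta\rangle\,d\nu_t.
\]
By (\ref{hardy}), $\int|d\beta-df\wedge\beta|^2d\nu_t\le C(E+D/t)$. Also $\int|F|^2d\nu_t\le2a+4\sigma^2E$, because $d\alpha=d\beta$. If $\sigma$ is small in terms of $\e$, Young's inequality gives
\be\label{Dprime}
D'\ge(2-2\e)E-(\e/t+2)D-Ca.
\ee

Let $\delta$ be as in Lemma \ref{legap}, and let $\mathcal B$ be the set of $t\in(0,1]$ for which (\ref{good}) fails. If $\sigma\le4\e\delta^2$, Lemma \ref{leent} shows that
\be\label{bad}
\int_{\mathcal B\cap[\tau,t]}\frac{ds}s\le C+\e\log\frac t\tau,\qquad\tau\le t\le1.
\ee
For $t\notin\mathcal B$, Lemma \ref{legap} gives $(2-3\e)E\ge(1-3\e)D/t$. Hence for all $t\in(0,1]$, (\ref{Dprime}) implies
\[
D'\ge\e E+bD-Ca,\qquad b(t)=\frac{1-4\e-{\bf 1}_{\mathcal B}(t)}t-2.
\]
Put $\Phi(t)=\exp(-\int_\tau^tb)$. Then $(\Phi D)'\ge\Phi(\e E-Ca)$ almost everywhere. We have $\Phi\ge1/2$ on $[\tau,2\tau]$, and $\Phi(t)\le C(\tau/t)^{1-5\e}$ on $[\tau,1]$ by (\ref{bad}). Integrating from $\tau$ to $1$ and dividing by $\tau$,
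\[
\frac1\tau\int_\tau^{2\tau}E\,dt\le C\tau^{-5\e}D(1)+C\int_\tau^1\Big(\frac t\tau\Big)^{5\e}a(t)\frac{dt}t.
\]
Finally $D(1)\le\int|\alpha|^2d\nu_1$. For $t\in[\tau,2\tau]$, (\ref{ahl}) and (\ref{gauss}) give $\fint_{B(x,\sqrt\tau)}|d\alpha|^2dm\le CE(t)$.
\end{proof}

\section{Lower bound of harmonic radius}

Lemma \ref{ledecay} loses a small power of the scale. To compensate, we need to know that the harmonic radius is small only on a thin set. In this section $(M,g)$ is a closed Riemannian manifold, $n\ge3$ and $p>n/2$.

We recall the volume comparison of Petersen and Wei \cite{PW}, in the form given in \cite[Section 2.1]{TZz}. For $0<s<\ell$,
\be\label{pw}
\Big(\frac{|B(x,\ell)|}{\ell^n}\Big)^{\frac1{2p}}-\Big(\frac{|B(x,s)|}{s^n}\Big)^{\frac1{2p}}\le C(n,p)\Big(\ell^{2p-n}\int_{B(x,\ell)}|\Ric|^p\Big)^{\frac1{2p}}.
\ee

Let us say that $g$ is {\it normalized} if it satisfies (\ref{sob}) and $\|\Ric\|_{p,*}\le1$. Under the rescaling $g\mapsto\ell^{-2}g$ with $\ell\le1$, inequality (\ref{sob}) is preserved, and the new $\|\cdot\|_{p,*}$ norm of the Ricci tensor is at most $\ell^{2-n/p}$ times the old one.

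Suppose $g$ is normalized. Property S1 and (\ref{pw}) give (\ref{ahl}) for $m=dg$, with $\kappa=\kappa(n,p,s_0)$. Consequently a ball of radius $\ell\ge1$ is covered by $e^{C\ell}$ unit balls. By (\ref{sob}), the heat kernel is at most $Ct^{-n/2}e^{-d^2/(5t)}$ for $t\le1$ \cite{Da}. So Jensen's inequality shows that the heat semigroup $P_t=e^{t\Delta}$ satisfies
\be\label{Pt}
\|P_t\phi\|_\infty\le Ct^{-n/(2p)}\|\phi\|_{p,*},\qquad0<t\le1.
\ee
In particular
\be\label{kato}
k_t:=\sup_M\int_0^tP_s|\Ric|\,ds\le Ct^{1-n/(2p)}\|\Ric\|_{p,*},\qquad0<t\le1.
\ee

\begin{definition}
Fix $\theta\in(0,1/10)$. The harmonic radius $r_h(x)$ is the supremum of all $\ell$ such that $B(x,\ell)$ carries harmonic coordinates in which
\[
e^{-\theta}I\le(g_{ij})\le e^\theta I,\qquad\ell^{1-\frac n{2p}}\|\p g\|_{L^{2p}}+\ell^{2-\frac np}\|\p^2g\|_{L^p}\le\theta.
\]
\end{definition}

The function $r_h$ is positive and $1$-Lipschitz. The following lemma is essentially Anderson's \cite{An}; see also \cite{Pe}, \cite[Theorem 2.35]{TZz} and \cite[Section 4]{TZq}. We recall the argument in order to include the entropy condition.

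\begin{lemma}\label{lehr}
There are $\eta=\eta(n)\in(0,1)$ and $c=c(n,p,\theta)>0$ such that the following holds. Let $B=B(x,\ell)$ satisfy $\ell^{2-n/p}\|\Ric\|_{L^p(B)}\le1$ and one of the conditions

1. the injectivity radius is at least $\ell$ at every point of $B$;

2. $|B(y,s)|\ge(1-\eta)\omega_ns^n$ for all $y\in B$ and $s\le\ell$;

3. $\mu(g,\tau,B)\ge-\eta$ for all $0<\tau\le\ell^2$.

\noindent Then $r_h(x)\ge c\ell$.
\end{lemma}

\begin{proof}
By Anderson's gap theorem \cite{An} we can choose $\eta(n)$ so that a complete Ricci flat manifold with asymptotic volume ratio at least $1-\eta$ is $\R^n$. Take $\ell=1$ and suppose there is a sequence with $r_h(x_i)\to0$. Choose $y_i$ minimizing $r_h(y)/(1-d(x_i,y))$ over $B(x_i,1)$, and rescale so that $r_h(y_i)=1$. On balls about $y_i$ with radii tending to infinity we then have $r_h\ge1/2$, and the $L^p$ norm of $\Ric$ tends to $0$.

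A subsequence converges weakly in $W^{2,p}_{loc}$ to a complete pointed manifold $(X,y)$. In harmonic coordinates $g^{ab}\p_a\p_bg_{ij}=-2R_{ij}+Q(g,\p g)$ with $Q$ quadratic in $\p g$, and $W^{1,p}$ embeds compactly in $L^{2p}$. So the convergence is strong, and $X$ is smooth and Ricci flat. The harmonic radius is continuous under strong convergence \cite{An,Pe}, so $X$ is not $\R^n$. Each condition contradicts this.

{\it Case 1.} Minimizing segments from $y_i$ extend in both directions to minimizing segments of length tending to infinity. So every point of $X$ lies on a line through $y$. The splitting theorem gives $X=\R^n$.

{\it Case 2.} The volume bound passes to the limit, and the gap theorem applies.

{\it Case 3.} In the limit, $\mu(g_X,\tau,X)\ge-\eta$ for all $\tau>0$. Let $d=d(y,\cdot)$ and $Z(\tau)=\int_Xe^{-d^2/(4\tau)}$. The test function $w^2=e^{-d^2/(4\tau)}/Z$, admissible by approximation, gives
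\[
2\tau\frac{Z'}Z-n+\log\frac Z{(4\pi\tau)^{n/2}}\ge-\eta.
\]
By the Bishop-Gromov theorem, $Z/(4\pi\tau)^{n/2}$ decreases to the asymptotic volume ratio. In particular $2\tau Z'/Z\le n$. So this ratio is at least $e^{-\eta}\ge1-\eta$, and the gap theorem applies.
\end{proof}

We shall use the following result of Carron, Mondello and Tewodrose \cite[Theorem A]{CMT1}. Suppose that a sequence of closed pointed $n$-manifolds satisfies $k_t\le At^{a}$ for $t\le1$, with fixed $A,a>0$, and that the volumes of unit balls are bounded below. Then a subsequence converges in the pointed Gromov-Hausdorff sense, and the volumes of balls converge to the $n$-dimensional Hausdorff measures of the limit balls. Moreover, at almost every point of the limit the unique tangent cone is $\R^n$. By (\ref{kato}) this applies to normalized metrics.

\begin{lemma}\label{lepor}
Let $g$ be normalized and put $r(x)=\min\{r_h(x),1/10\}$. There are positive constants $c_0,c,\gamma,C$, depending only on $n,p,s_0,\theta$, such that the following holds for $0<s\le1$, with
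\[
Z_s=\{z:\ c_0s/2\le r(z)\le3s\}.
\]

(a). If $r(x)\le s$, then $|B(x,2s)\cap Z_s|\ge cs^n$.

(b). For every $x$, $\int_{B(x,2s)}(s/r)^\gamma\,dg\le Cs^n$.
\end{lemma}

\begin{proof}
We claim that each ball $B(x,s)$ contains a point $y$ with $r_h(y)\ge c_0s$, for a uniform $c_0\le1/10$. By scaling we may take $s=1$. If the claim fails, there are normalized $(M_i,g_i,x_i)$ with $c_i=\sup_{B(x_i,1)}r_h\to0$. Pass to a limit, and choose a point with tangent cone $\R^n$ at distance less than $1/2$ from the base point. Along a diagonal subsequence we find $y_i\in B(x_i,1/2)$ and $\ell_i\to0$ such that
\[
c_i/\ell_i\to0,\qquad(M_i,\ell_i^{-2}g_i,y_i)\to\R^n.
\]
The rescaled metrics are again normalized, so $|B(y_i,\ell_i)|/(\omega_n\ell_i^n)\to1$. For $z\in B(y_i,\zeta\ell_i)$, apply (\ref{pw}) to the ball $B(z,(1+\zeta)\ell_i)$, which contains $B(y_i,\ell_i)$. If $\zeta=\zeta(n)$ is small and $i$ is large, this shows that $B(y_i,\zeta\ell_i)$ satisfies condition 2 of Lemma \ref{lehr}. Thus $c_i\ge r_h(y_i)\ge c\zeta\ell_i$, a contradiction.

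(a). If $r(x)\le s$, the point $y$ of the claim satisfies $c_0s\le r(y)\le2s$. Hence $B(y,c_0s/2)\subset B(x,2s)\cap Z_s$.

(b). Put $\Omega_\ell=\{y\in B(x,2s+\ell):r(y)\le\ell\}$. These sets increase with $\ell$. If $\ell\le s$ and $y\in\Omega_\ell$, then $B(y,2\ell)\cap Z_\ell\subset\Omega_{3\ell}\setminus\Omega_{c_0\ell/4}$. By (a) and Fubini's theorem,
\[
|\Omega_{c_0\ell/4}|\le|\Omega_\ell|\le C\big(|\Omega_{3\ell}|-|\Omega_{c_0\ell/4}|\big).
\]
So $|\Omega_{c_0\ell/4}|\le\frac C{1+C}|\Omega_{3\ell}|$. Iteration gives $|\Omega_\ell|\le C(\ell/s)^{2\gamma}s^n$ for $\ell\le s$ and some $\gamma>0$. This implies (b).
\end{proof}

\section{$L^q$ bounds for the complex Hessian}

We now combine the last two sections. To pass from an integral Ricci bound to (\ref{BE}) we use the time change of Carron, Mondello and Tewodrose \cite[Theorem A]{CMT2}. It says that if $k_1<1/(3(n-2))$, there is $h\in C^2(M)$ with $0\le h\le4k_1$ such that $(M,e^{2h}g,e^{2h}dg)$ satisfies the Bakry-\'Emery condition with lower bound $-4k_1$ and dimension $n+4(n-2)^2k_1$.

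\begin{proof}[Proof of Theorem \ref{thcz}]
{\it Step 1. Choice of constants.}
Rescale by a factor depending only on $n,p,\Lambda$ so that $g$ is normalized. The number $\theta=\theta(n,q)$ will be fixed in Step 3. Let $r(x)$ and $\gamma$ be as in Lemma \ref{lepor}, and put $\e=\gamma/(2q)$. Let $\sigma$ be given by Lemma \ref{ledecay} for this $\e$, and for a constant $\kappa$ which works for all metrics and measures within a factor $2$ of a normalized one.

These constants are the same for all normalized metrics. So by (\ref{kato}) we can rescale once more, by a fixed factor, to make $k_1$ as small as we wish in terms of $\sigma$ and $n$. By the covering property in Section 4, it suffices to prove (\ref{cz}) for this last metric.

\medskip
{\it Step 2. The estimate down to the harmonic radius.}
Take $h$ from the time change and approximate it in $C^2$ by a smooth function. We get $\bar g=e^{2h}g$ and $m=e^{2h}dg$ which satisfy (\ref{BE}) with $N=n+\sigma$, and (\ref{ahl}), with $|e^{2h}-1|\le\sigma/2$. For $2$-forms, $\langle\cdot,\cdot\rangle_{\bar g}\,dm=e^{-2h}\langle\cdot,\cdot\rangle_g\,dg$. So the equation for $\alpha$ becomes
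\[
d_m^*(d\alpha-\bar F)=0,\qquad\bar F=e^{2h}F-(e^{2h}-1)\,d\alpha,
\]
with the adjoint taken in $\bar g$. Since $|\bar F|_{\bar g}\le|F|_g+\sigma|d\alpha|_{\bar g}$, Lemma \ref{ledecay} applies with $G=|F|_g$.

Let $\mathcal S=\{1,\frac12,\frac14,\dots\}$. For $s\in\mathcal S$ define
\[
F_s(x)^2=s^{-n}\int_M|F(y)|^2e^{-d(x,y)^2/(As^2)}dg(y),
\]
where $A$ is a large uniform constant. Lemma \ref{ledecay} with $\tau=4\ell^2$ and (\ref{gauss}) give, for $\ell\le1/10$ and in terms of $g$,
\[
\fint_{B(x,\ell)}|d\alpha|^2\le C\ell^{-2\e}\|\alpha\|_{2,*}^2+C\sum_{s\in\mathcal S,\ s\ge\ell}(s/\ell)^{2\e}F_s(x)^2.
\]
The sum is at most $C\max_s(s/\ell)^{4\e}F_s(x)^2$. Take $\ell=r(x)$ and recall that $2\e q=\gamma$. We obtain
\be\label{morrey}
\Big(\fint_{B(x,r(x))}|d\alpha|^2\Big)^{q/2}\le Cr(x)^{-\gamma}\|\alpha\|_{2,*}^q+C\sum_{s\in\mathcal S,\ s\ge r(x)}\Big(\frac s{r(x)}\Big)^\gamma F_s(x)^q.
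\ee

\medskip
{\it Step 3. The estimate below the harmonic radius.}
Work in harmonic coordinates on $B(x,r(x)/2)$, centered at $x$. The form $\xi=d\alpha$ satisfies $d\xi=0$ and $d_0^*(\xi-F')=0$, where $d_0^*$ is the Euclidean adjoint and
\[
|F'|\le C|F|+C\theta|\xi|.
\]
Thus $(dd_0^*+d_0^*d)\xi=dd_0^*F'$. On a Euclidean ball $B_b$, the form $\xi$ is therefore the sum of a Calder\'on-Zygmund transform of $F'{\bf 1}_{B_b}$ and a form with harmonic coefficients. For $a<b\le r(x)/4$ it follows that
\[
\|\xi\|_{L^q(B_a)}\le C\|F'\|_{L^q(B_b)}+C(b-a)^{\frac nq-\frac n2}\big(\|\xi\|_{L^2(B_b)}+\|F'\|_{L^2(B_b)}\big),
\]
with $C=C(n,q)$. Fix $\theta=\theta(n,q)$ so small that the resulting coefficient of $\|\xi\|_{L^q(B_b)}$ is at most $1/2$. Property S4, with the direction reversed, gives
\be\label{local}
\fint_{B(x,r(x)/16)}|d\alpha|^q\le C\fint_{B(x,r(x)/2)}|F|^q+C\Big(\fint_{B(x,r(x))}|d\alpha|^2\Big)^{q/2}.
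\ee

\medskip
{\it Step 4. Summation.}
Fix $x_0$ and integrate (\ref{local}) over $x\in B(x_0,2)$. As $r$ is $1$-Lipschitz, Fubini's theorem shows that the left side is at least $c\int_{B(x_0,1)}|d\alpha|^q$, and that the first term on the right contributes at most $C\|F\|_{q,*}^q$. For the second term we use (\ref{morrey}). By Lemma \ref{lepor}(b) with $s=1$, its first part contributes at most $C\|\alpha\|_{2,*}^q$. It remains to bound $\sum_{s\in\mathcal S}I_s$, where
\[
I_s=\int_{B(x_0,2)\cap\{r\le s\}}(s/r(x))^\gamma F_s(x)^q\,dg(x).
\]

Put $\mathcal M(z)=\sup\{F_s(x):s\in\mathcal S,\ d(x,z)<2s\}$. If $r(x)\le s$, Lemma \ref{lepor}(a) gives
\[
F_s(x)^q\le Cs^{-n}\int_{B(x,2s)\cap Z_s}\mathcal M^q\,dg.
\]
By Fubini's theorem and Lemma \ref{lepor}(b),
\[
I_s\le C\int_{B(x_0,4)\cap Z_s}\mathcal M(z)^q\Big(s^{-n}\int_{B(z,2s)}(s/r)^\gamma dg\Big)dg(z)\le C\int_{B(x_0,4)\cap Z_s}\mathcal M^q\,dg.
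\]
The sets $Z_s$, $s\in\mathcal S$, have bounded overlap. Hence $\sum_sI_s\le C\int_{B(x_0,4)}\mathcal M^q$. Splitting the integral that defines $F_s$ into annuli about $z$, we see that
\[
\mathcal M(z)^2\le C\sup_{0<\ell\le1}\fint_{B(z,\ell)}|F|^2+C\|F\|_{2,*}^2.
\]
Since $q/2>1$ and the measure is locally doubling, the Hardy-Littlewood theorem gives $\sum_sI_s\le C\|F\|_{q,*}^q$. This proves (\ref{cz}).

In the K\"ahler case take $\alpha=d^cv=-dv\circ J$, so that $d\alpha=2\ddb v$. The K\"ahler identities give $d^*dd^cv=-d^c\Delta v=d^*((\Delta v)\omega)$. So (\ref{czk}) is (\ref{cz}) with $F=(\Delta v)\omega$.
\end{proof}

\section{Proof of theorems}

Theorem \ref{thcz} assumes the Ricci bound that we want to prove. We remove the circularity by a blow up argument, which needs neither the class condition nor the volume bound. The weight $e^{v/2}$ in the proof is the one used by Chen and Cheng \cite{CC} for metrics of constant scalar curvature.

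\begin{lemma}\label{leblow}
Let $(M,g,J)$ be a closed K\"ahler manifold satisfying (\ref{sob}) and $\Ric+\HJ u=\Theta$, where
\[
\|u\|_\infty+\|\Theta\|_{p,*}+\|R\|_{p,*}\le\Lambda,\qquad n/2<p<\infty.
\]
Then $\|\Ric\|_{p,*}\le C(n,p,\Lambda,s_0)$.
\end{lemma}

\begin{proof}
By (\ref{kato}) there is $\sigma_0\in(0,1]$ such that (\ref{sob}) and $\|\Ric\|_{p,*}\le\sigma_0$ imply $k_1\le1/4$. The quantity
\[
K(\ell)=\sup_x\ \ell^{2-n/p}\|\Ric\|_{L^p(B(x,\ell))}
\]
is continuous and nondecreasing, and tends to $0$ with $\ell$. By the covering property it suffices to find a uniform $\ell\in(0,1]$ with $K(\ell)\le\sigma_0$. If there is none, we find a sequence of manifolds and $\ell_i\to0$ with $K(\ell_i)=\sigma_0$. Rescale by $\ell_i^{-2}$ and drop the index. Since $\Delta u=\operatorname{tr}\Theta-R$, we have
\be\label{resc}
\|\Ric\|_{p,*}=\sigma_0,\qquad|u|\le\Lambda,\qquad\|\Theta\|_{p,*}+\|\Delta u\|_{p,*}\to0.
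\ee
The rescaled metrics are normalized. As $p>2$, (\ref{czk}) holds for them with $q=p$ and a uniform constant.

\medskip
{\it Step 1. Smoothing the potential.}
For a smooth function $\phi$ put $\phi_t=P_t\phi$ and $S=\sup_{M\times(0,1]}t|\nabla\phi_t|^2$. Bochner's formula gives
\[
(\p_t-\Delta)\big(t|\nabla\phi_t|^2+\tfrac12\phi_t^2\big)\le2|\Ric|\,S.
\]
By Duhamel's formula $S\le\frac12\|\phi\|_\infty^2+2k_1S$. Hence
\be\label{grad}
\|\nabla P_t\phi\|_\infty\le t^{-1/2}\|\phi\|_\infty,\qquad0<t\le1.
\ee
Put $v=P_1u$ and $w=u-v=-\int_0^1P_t\Delta u\,dt$. Note that $\Delta v=P_{1/2}P_{1/2}\Delta u$. From (\ref{Pt}), (\ref{resc}) and (\ref{grad}),
\be\label{vw}
|v|\le\Lambda,\quad|\nabla v|\le\Lambda,\quad\|w\|_\infty+\|\Delta v\|_\infty+\|\nabla\Delta v\|_\infty\to0.
\ee
Thus $\|\Delta w\|_{p,*}\to0$, and $\|\nabla w\|_{2,*}\to0$ by Caccioppoli's inequality. Now (\ref{czk}) gives $\|\HJ w\|_{p,*}\to0$. In other words,
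\be\label{veq}
\Ric+\HJ v=\Theta',\qquad\|\Theta'\|_{p,*}\to0.
\ee

\medskip
{\it Step 2. We prove that $\|\nabla v\|_\infty\to0$.}
Let $X=\nabla v$ and $Q=e^{v/2}|X|^2$. Write $\nabla^2v=A^++A^-$, with $A^+=\HJ v$. In Bochner's formula for $Q$, the terms $A^+(X,X)$ cancel by (\ref{veq}), and we are left with
\[
\begin{aligned}
e^{-v/2}\Delta Q={}&2|A^+|^2+2|A^-|^2+2A^-(X,X)+\tfrac14|X|^4\\
&+2\Theta'(X,X)+2\langle\nabla\Delta v,X\rangle+\tfrac12|X|^2\Delta v.
\end{aligned}
\]
The $J$-anti-invariant part of $X\otimes X$ has norm $|X|^2/\sqrt2$. So $2A^-(X,X)\ge-2|A^-|^2-\frac14|X|^4$, and the first line on the right is nonnegative. By (\ref{vw}) and (\ref{veq}), $\Delta Q\ge-\xi$ with $\xi\ge0$ and $\|\xi\|_{p,*}\to0$.

Fix $T>0$. By (\ref{Pt}), uniformly on $M$ and for $t\le T$,
\[
Q\le P_tQ+\int_0^TP_s\xi\,ds=P_tQ+o(1).
\]
On the other hand $\Delta v^2\ge cQ-o(1)$, so
\[
c\int_0^TP_tQ\,dt\le P_T(v^2)-v^2+o(1)\le\Lambda^2+o(1).
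\]
Hence $\limsup\|Q\|_\infty\le\Lambda^2/(cT)$. Since $T$ is arbitrary, the claim follows.

\medskip
Applying (\ref{czk}) to $v$, we get $\|\HJ v\|_{p,*}\to0$. Then $\|\Ric\|_{p,*}\to0$ by (\ref{veq}), which contradicts (\ref{resc}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thric}]
By Lemma \ref{lepot} we can choose the Ricci potential with $|u|\le C$. Lemma \ref{leblow} with $\Theta=\lambda g$ bounds $\|\Ric\|_{p,*}$. By Property S1 and the volume bound, $M$ is covered by a bounded number of unit balls.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thcomp}]
Take $\eta$ from Lemma \ref{lehr}. We may assume $r_0\le1$. We first check a uniform Sobolev inequality for functions with compact support in $B(x,r_0/4)$. Under (a), Croke's inequality \cite{Cr} gives $|\p\Omega|^n\ge c(n)|\Omega|^{n-1}$ for domains $\Omega$ in this ball, and this implies the Sobolev inequality. Under (b), Property S2 with $W=\max(R,0)$ gives
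\[
\|w\|_{2^*}^2\le C\int(|\nabla w|^2+|R|w^2+w^2),
\]
and the term with $R$ is absorbed by Property S3.

In both cases Property S1 and $|M|\le\Lambda$ show that $M$ is covered by a bounded number of balls of radius $r_0/10$. So the diameter is bounded, and Lipschitz cut-off functions give (\ref{sob}) with a uniform $s_0$. Theorem \ref{thric} now bounds $\|\Ric\|_p$. Lemma \ref{lehr}, applied at a small fixed scale, bounds $r_h$ from below on $M$. Precompactness of the metrics follows from the convergence theorem for manifolds with bounded diameter and harmonic radius bounded below \cite{An,Pe}. Since $\nabla J=0$, the complex structures are bounded in $W^{2,p}$ in the same charts. If $|R|\le\Lambda$, all this applies for every finite $p$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{colim}]
By Theorem \ref{thric} and Property S1, the manifolds have bounded diameter and satisfy $\|\Ric\|_p\le C$ and $|B(x,\ell)|\ge\kappa\ell^n$ for $\ell\le1$. For K\"ahler manifolds with these bounds, it is proved in \cite[Section 2]{TZz} that a subsequence converges, that the singular set of the limit is closed and has codimension at least $4$, and that the metrics converge in a H\"older topology on its complement. Near a point of the complement, condition 2 of Lemma \ref{lehr} holds at a small fixed scale. This gives the stated exponents.
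\end{proof}

\begin{proof}[Proof of Theorem \ref{thflow}]
Along (\ref{krf}) the scalar curvature is uniformly bounded, by Perelman's estimate \cite{ST}. Inequality (\ref{sob}) holds with a uniform constant by \cite{Z,Ye}. The volume is constant. So Theorem \ref{thric} applies to every time slice and every $p\in(n/2,\infty)$. Smaller $p$ follow from H\"older's inequality.
\end{proof}

We end with two examples showing that the range $n/2<p<\infty$ is the right one.

\medskip
\noindent{\it Observation. On ${\bf CP}^{n/2}$, $n\ge4$, there are sequences of K\"ahler metrics in $2\pi c_1$ with the following properties.

1. The scalar curvatures are bounded and the injectivity radii are bounded below, but $\sup|\Ric|\to\infty$. In particular the metrics are not bounded in $C^{1,1}$.

2. The norms $\|R\|_{n/2}$ are bounded and condition (b) of Theorem \ref{thcomp} holds with a fixed $r_0$, but no subsequence converges in $C^0$.}
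\medskip

Let $\omega_0$ be the Fubini-Study metric, in holomorphic coordinates with $g_{i\bar j}=\delta_{ij}+O(|z|^2)$. Put $\Delta_0=\sum\p_i\p_{\bar i}$ and $P=|z_1|^4-|z_2|^4$. Then $\Delta_0^2P=0$, but $\p\bar\p\Delta_0P\ne0$. Let $\chi$ be a cut-off function in the chart, equal to $1$ near $0$, and let $\e>0$ be small. We consider the metrics $\omega_0+\ddb\varphi_k$.

For the first example take $\varphi_k=\e P(z)\sum_{j=1}^k\chi(2^jz)$. At each point only boundedly many of the cut-off functions are not locally constant. So, uniformly in $k$,
\[
|\p^l\varphi_k|\le C\e|z|^{4-l}(1+|\log|z||)\quad(l\le4),\qquad|\Delta_0^2\varphi_k|\le C\e.
\]
The scalar curvature differs from a fixed multiple of $\Delta_0^2\varphi_k$ by a bounded term, so it is bounded. At the origin the Ricci form is $\omega_0-\e k\ddb\Delta_0P$, which is unbounded.

The metrics are close to $\omega_0$ in $C^1$. So short geodesics are almost straight in coordinates, and there are no short geodesic loops. Since $|Rm|\le C(1+|\log|z||)$, along a geodesic of small length $\ell$ we have $\int|Rm|\le C\ell(1+|\log\ell|)$. A Jacobi field $Y$ vanishing at both ends satisfies
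\[
\int|Y'|^2\le\sup|Y|^2\int|Rm|\le\ell\int|Y'|^2\int|Rm|,
\]
so $Y=0$ if $\ell$ is small. Klingenberg's lemma bounds the injectivity radii from below. By the proof of Theorem \ref{thcomp} the Sobolev constants are bounded as well, so Theorem \ref{thric} fails for $p=\infty$.

For the second example take $\varphi_k=\e k^{-2}(\chi P)(kz)$. For large $k$, on balls of a small fixed radius, these metrics are within a factor $1+C\e$ of the Euclidean one, and the $L^{n/2}$ norm of $R$ is at most $C\e$. The Euclidean Sobolev and logarithmic Sobolev inequalities give $\mu\ge-C\e$ on such balls, for all $\tau$. If a subsequence converged in $C^0$, its blow up at the origin by the factor $k^2$ would be Euclidean. But this blow up is the Euclidean metric plus $\e\ddb(\chi P)$, whose Ricci curvature does not vanish at $0$.

\begin{thebibliography}{CMT2}

\bibitem[An]{An} M. T. Anderson, Convergence and rigidity of manifolds under Ricci curvature bounds, Invent. Math. 102 (1990).

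\bibitem[BGL]{BGL} D. Bakry, I. Gentil and M. Ledoux, Analysis and geometry of Markov diffusion operators, Springer, 2014.

\bibitem[Ba]{Ba} R. H. Bamler, Convergence of Ricci flows with bounded scalar curvature, Ann. of Math. 188 (2018).

\bibitem[Ca]{Ca} H.-D. Cao, Deformation of K\"ahler metrics to K\"ahler-Einstein metrics on compact K\"ahler manifolds, Invent. Math. 81 (1985).

\bibitem[CMT1]{CMT1} G. Carron, I. Mondello and D. Tewodrose, Limits of manifolds with a Kato bound on the Ricci curvature, arXiv:2102.05940.

\bibitem[CMT2]{CMT2} G. Carron, I. Mondello and D. Tewodrose, Kato meets Bakry-\'Emery, arXiv:2305.07428.

\bibitem[ChT]{ChT} J. Cheeger and G. Tian, On the cone structure at infinity of Ricci flat manifolds with Euclidean volume growth and quadratic curvature decay, Invent. Math. 118 (1994).

\bibitem[CC]{CC} X. Chen and J. Cheng, On the constant scalar curvature K\"ahler metrics (I): a priori estimates, J. Amer. Math. Soc. 34 (2021).

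\bibitem[CW]{CW} X. Chen and B. Wang, Space of Ricci flows (II), arXiv:1405.6797.

\bibitem[Chi]{Chi} S.-K. Chiu, Subquadratic harmonic functions on Calabi-Yau manifolds with maximal volume growth, arXiv:1905.12965.

\bibitem[CH]{CH} R. J. Conlon and H.-J. Hein, Asymptotically conical Calabi-Yau manifolds, I, Duke Math. J. 162 (2013).

\bibitem[Cr]{Cr} C. B. Croke, Some isoperimetric inequalities and eigenvalue estimates, Ann. Sci. \'Ecole Norm. Sup. 13 (1980).

\bibitem[Da]{Da} E. B. Davies, Heat kernels and spectral theory, Cambridge Univ. Press, 1989.

\bibitem[GP]{GP} B. G\"uneysu and S. Pigola, The Calder\'on-Zygmund inequality and Sobolev spaces on noncompact Riemannian manifolds, Adv. Math. 281 (2015).

\bibitem[He]{He} E. Hebey, Nonlinear analysis on manifolds: Sobolev spaces and inequalities, Courant Lecture Notes 5, 2000.

\bibitem[HS]{HS} H.-J. Hein and S. Sun, Calabi-Yau manifolds with isolated conical singularities, Publ. Math. IH\'ES 126 (2017).

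\bibitem[JS]{JS} W. Jian and J. Song, Type I estimates for the K\"ahler-Ricci flow I, arXiv:2609.39620.

\bibitem[JLZ]{JLZ} R. Jiang, H. Li and H. Zhang, Heat kernel bounds on metric measure spaces and some applications, Potential Anal. 44 (2016).

\bibitem[Ji]{Ji} W. Jiang, Bergman kernel along the K\"ahler Ricci flow and Tian's conjecture, arXiv:1311.0428.

\bibitem[KMM]{KMM} J. Koll\'ar, Y. Miyaoka and S. Mori, Rational connectedness and boundedness of Fano manifolds, J. Differential Geom. 36 (1992).

\bibitem[Li1]{Li1} X.-D. Li, Liouville theorems for symmetric diffusion operators on complete Riemannian manifolds, J. Math. Pures Appl. 84 (2005).

\bibitem[Li2]{Li2} X.-D. Li, Perelman's entropy formula for the Witten Laplacian on Riemannian manifolds via Bakry-Emery Ricci curvature, Math. Ann. 353 (2012).

\bibitem[LZ]{LZ} Y. Li and J. Zhang, Scalar curvature bounds and tangent cones for K\"ahler-Ricci shrinkers, arXiv:2610.05643.

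\bibitem[Ni]{Ni} L. Ni, The entropy formula for linear heat equation, J. Geom. Anal. 14 (2004).

\bibitem[P]{P} G. Perelman, The entropy formula for the Ricci flow and its geometric applications, arXiv:math/0211159.

\bibitem[Pe]{Pe} P. Petersen, Convergence theorems in Riemannian geometry, in Comparison geometry, MSRI Publ. 30, 1997.

\bibitem[PW]{PW} P. Petersen and G. Wei, Relative volume comparison with integral curvature bounds, Geom. Funct. Anal. 7 (1997).

\bibitem[ST]{ST} N. Sesum and G. Tian, Bounding scalar curvature and diameter along the K\"ahler Ricci flow (after Perelman), J. Inst. Math. Jussieu 7 (2008).

\bibitem[TZq]{TZq} G. Tian and Q. S. Zhang, A compactness result for Fano manifolds and K\"ahler Ricci flows, arXiv:1404.3783.

\bibitem[TZz]{TZz} G. Tian and Z. Zhang, Regularity of K\"ahler-Ricci flows on Fano manifolds, Acta Math. 216 (2016); arXiv:1310.5897.

\bibitem[Ye]{Ye} R. Ye, The logarithmic Sobolev and Sobolev inequalities along the Ricci flow, Commun. Math. Stat. 3 (2015).

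\bibitem[Z]{Z} Q. S. Zhang, A uniform Sobolev inequality under Ricci flow, Int. Math. Res. Not. (2007), with erratum.

\end{thebibliography}

\end{document}
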